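\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sU}{\mathcal U}
\newcommand{\sW}{\mathcal W}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Map}{Map}
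\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\addtocounter{section}{-1}
\title{The homotopy coniveau tower of a motivic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levine identified the homotopy coniveau tower of an $S^1$-spectrum over an infinite perfect field with Voevodsky's slice tower. We remove the hypothesis of stability and determine what happens over every field. For an arbitrary pointed motivic space, the $d$th term of the tower is its universal approximation by colimits of quotients $Y/(Y\setminus W)$ with $W$ of codimension at least $d$. These approximations form the slice tower if and only if the field is perfect. We also obtain an explicit formula for the higher birational localizations of a sufficiently connected motivic space, and a Whitehead theorem for iterated $\P^1$-loop spaces.
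\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to carry the comparison of the homotopy coniveau tower with the slice tower from spectra over an infinite perfect field to spaces over an arbitrary field.

Let $\sF$ be a pointed motivic space over a field $k$ and let $X$ be a smooth $k$-scheme. Consider the sections of $\sF$ on $X\times\Delta^n$ with support in a closed subset meeting all faces in codimension $\ge d$. As $n$ varies, these form a simplicial space. Writing $\sF^{(d)}(X)$ for its realization, we have the \emph{homotopy coniveau tower}
\[
\ldots\to\sF^{(d+1)}(X)\to\sF^{(d)}(X)\to\ldots\to\sF^{(0)}(X)\simeq\sF(X).
\]
For presheaves of spectra this construction is due to Levine \cite{L2,L3}, extending that of Friedlander and Suslin \cite{FS} for $K$-theory. His main theorem \cite[Theorem 7.1.1]{L3} says that, for an $S^1$-spectrum over an infinite perfect field, it is the slice tower of Voevodsky \cite{V}.

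There are two natural filtrations on the category $\sH_*(k)$ of pointed motivic spaces. Let $T\simeq\P^1$ be the Tate sphere. Let $\Sigma^d_T\sH_*(k)$ be the full subcategory generated under colimits by the spaces $T^d\wedge Y_+$, with $Y$ smooth. Let $\sC_d(k)\supset\Sigma^d_T\sH_*(k)$ be the one generated under colimits by the quotients $Y/(Y\setminus W)$, with $\codim_YW\ge d$. The right adjoints to the two inclusions give natural maps
\[
f_d\sF\to c_d\sF\to\sF.
\]
The $f_d\sF$ form the unstable slice tower. Our main result is the following.

\begin{thmA}
Let $k$ be a field and let $d\ge1$.
\begin{enumerate}
\item For every pointed motivic space $\sF$ and every smooth $k$-scheme $X$, the natural maps
\[
\sF^{(d)}(X)\longleftarrow(c_d\sF)^{(d)}(X)\longrightarrow(c_d\sF)(X)
\]
are equivalences.
\item The transformation $f_d\to c_d$ is an equivalence if and only if $k$ is perfect.
\end{enumerate}
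Both assertions hold for $S^1$-spectra as well.
\end{thmA}

No connectivity or nilpotence is assumed of $\sF$. Levine's theorem is the case of spectra over an infinite perfect field. Over a finite field his additional descent axiom A3 is not needed. Over an imperfect field the comparison with the slice tower fails for every $d\ge1$, and (1) takes its place.

The sections of $\sF$ on the complements of the supports give a second space $\sF^{(0/d)}(X)$. Let $L_d$ be the localization of motivic spaces at the open immersions whose complement has codimension $\ge d$.

\begin{thmB}
Let $k$ be a field, let $d\ge1$, and let $\sF$ be a $(d-1)$-connected pointed motivic space. For every smooth $k$-scheme $X$ there is a natural equivalence $\sF^{(0/d)}(X)\simeq(L_d\sF)(X)$.
\end{thmB}

For $d=1$, this says that the birational localization of a connected motivic space is computed by evaluating it on semi-local simplices. We deduce that $L_d$ preserves fiber sequences of $(d-1)$-connected spaces, and that $\Omega_Tc_{d+1}\simeq c_d\Omega_T$ over every field. For $k$ perfect we also deduce that $\Omega^d_T$ is conservative on $\sC_d(k)$.

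The functors in these statements have been studied before, by other means. Unstable slice towers were introduced by Pelaez \cite{Pe2} and Levine \cite{L4}. Asok, Bachmann and Hopkins \cite{ABH} developed a theory of weakly cellular covers, which takes the stable theorem as an input; we compare it with ours in Remark~\ref{rem:ABH}. The localizations $L_d$ are due to Pelaez \cite{Pe1,Pe2}. Bachmann and Elmanto \cite{BE} used them to reprove Voevodsky's slice conjectures, and Maity \cite{Ma1,Ma2} studies them as an abstractly defined unstable counterpart of the coniveau tower. On the side of the explicit tower, the closest precursor known to us is the work of Bachmann and Yakerson \cite{BY} on its degreewise truncations for strictly homotopy invariant sheaves. D\'eglise, Feld and Jin \cite{DFJ} treat the functoriality of the $\P^1$-stable tower over more general bases, and D\'eglise and Pawar \cite{DP} treat the ordinary coniveau filtration of a space.

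Three steps of the stable argument have no evident analog for spaces. First, realization of simplicial spaces need not preserve fiber sequences. We show that the spaces of simplices of $\sF^{(0/d)}(X)$ are connected when $\sF$ is $(d-1)$-connected, which removes this difficulty. Second, the localization theorem of Bloch and Levine gives information only on homology; we apply it to loop spaces. Third, the moving lemma of \cite{L2} is additive in nature. We replace it by a local moving lemma, valid for every Nisnevich sheaf of pointed spaces. The localization theorem is the only result of \cite{L3} that we use.

\section{Spaces, supports and connectivity}

\subsection{Notation}
Let $\Sm/k$ be the category of smooth separated $k$-schemes of finite type. We work in $\infty$-categories, so that limits, colimits and fibers are understood in the homotopy sense. A presheaf of spaces on $\Sm/k$ is a Nisnevich sheaf if and only if it takes $\emptyset$ to a point and elementary Nisnevich squares to cartesian squares. A \emph{motivic space} is an $\A^1$-invariant Nisnevich sheaf of spaces, and an \emph{$S^1$-spectrum} is such a sheaf of spectra. The motivic localization is the colimit of the iterates of $\Sing\sP=|\sP(-\times\Delta^\bullet)|$ followed by sheafification \cite{MV}.

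For a pointed presheaf $\sF$ and a closed subset $W\subset Y$, put
\[
\sF^W(Y):=\fib\bigl(\sF(Y)\to\sF(Y\setminus W)\bigr)=\Map_*(Y/(Y\setminus W),\sF).
\]
For $O\subset Y$ open we write $\sF^W(O)$ for $\sF^{W\cap O}(O)$. If $\sF$ is a sheaf, then $\sF^W(Y)$ is unchanged on replacing $Y$ by an \'etale neighborhood of $W$; we call this \emph{excision}. We set $T=\A^1/(\A^1\setminus0)$. Stratifying $W$ and applying the purity theorem \cite[\S3, Theorem 2.23]{MV} gives:
\begin{enumerate}
\item[(P)] If $k$ is perfect, $Y/(Y\setminus W)$ is a finite iterated cofiber extension of spaces $T^e\wedge Z_+$, with $Z$ smooth and $e\ge\codim_YW$.
\end{enumerate}

A presheaf is evaluated on a cofiltered limit of smooth schemes, along affine \'etale maps, by taking the colimit. A \emph{function field} is the field of functions of an irreducible smooth $k$-scheme. If $K$ is a function field or a separable algebraic extension of $k$, the base change $\sF\mapsto\sF_K$ preserves colimits of motivic spaces and is computed by such evaluations \cite[Appendix A]{Ho}. In particular it preserves connectivity.

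\subsection{Connectivity}
A space is $(-1)$-connected if it is non-empty, and every space is $n$-connected for $n\le-2$. A map is $n$-connected if its fibers are $(n-1)$-connected. A sheaf is $n$-connected if its Nisnevich stalks are. We use two standard facts on simplicial spaces, \cite[Theorem B.4]{BF} and \cite[Lemma 2.4]{ER}:
\begin{enumerate}
\item[(R1)] Realization preserves a degreewise fiber sequence whose base is connected in each degree.
\item[(R2)] A map which is $(c-n)$-connected in degree $n$, for all $n$, has $c$-connected realization.
\end{enumerate}

The first lemma is a form of the usual bound on Nisnevich homotopy dimension; compare \cite[\S3]{CM}.

\begin{lem}\label{lem:extend}
Let $Y$ be a noetherian scheme of finite dimension, $\sF$ a sheaf of spaces on its small Nisnevich site, and $e$ an integer. Suppose that $\sF(S)$ is $(e-1-\dim S)$-connected whenever $S$ is the henselization of an \'etale $Y$-scheme at a point. Then:
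\begin{enumerate}
\item A section over an open subset extends to an open subset containing all points of codimension $\le e$.
\item Any two sections over $Y$ are homotopic on an open subset containing all points of codimension $\le e-1$.
\item $\sF(Y)$ is $(e-1-\dim Y)$-connected.
\end{enumerate}
\end{lem}

\begin{proof}
The hypothesis passes to noetherian limits of \'etale $Y$-schemes. We use induction on $\dim Y$, starting with the empty scheme.

For (1), let $O$ be a maximal open subset to which the section extends. Suppose that $Y\setminus O$ has a generic point $z$ of codimension $r\le e$, and let $S$ be the henselization at $z$. Then $\sF(S)$ is non-empty. Since $\dim(S\setminus z)\le r-1$, the space $\sF(S\setminus z)$ is connected by induction. Thus our section, restricted to $S\setminus z$, extends to $S$. Spreading out and gluing along an elementary Nisnevich square extends it over a neighborhood of $z$, a contradiction.

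Given $i\ge-1$ and a map $S^i\to\sF(Y)$, the sheaf of its extensions to the disk satisfies the hypothesis with $e-i-1$ in place of $e$. Applying (1) to this sheaf and the empty open subset gives (2) and (3).
\end{proof}

\begin{lem}\label{lem:generic}
Let $\sF$ be a pointed motivic space over a field $k$.
\begin{enumerate}
\item Let $Y\in\Sm/k$ be irreducible and quasi-projective. A section of $\sF$ over $Y$ which is null at the generic point is null on a neighborhood of any given finite set of closed points.
\item If $\sF(K)$ is $n$-connected for every infinite function field $K$, then $\sF$ is $n$-connected.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the section factors through a pointed map $Y/(Y\setminus Z)\to\sF$ for a proper closed subset $Z$. Let $S$ be the semi-local scheme of the given points. Panin's moving lemma \cite{Pa}, valid over any field, states that the map of Nisnevich sheaves $S\to Y/(Y\setminus Z)$ is $\A^1$-homotopic to the constant map at the base-point. This proves (1).

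For (2), take a section of $\Omega^i\sF$, $0\le i\le n$, on an irreducible affine $Y$. Apply (1) to its pull-back to $Y\times\A^1$ and restrict to $Y\times0$. We find that the section is null near each closed point of $Y$, hence near each point.
\end{proof}

\section{The homotopy coniveau tower}

\subsection{The construction}
Fix $d\ge1$. Let $\Delta^n$ be the algebraic simplex, with barycentric coordinates $t_0,\ldots,t_n$. A closed subset $W\subset X\times\Delta^n$ is \emph{good} if $W\cap(X\times\sigma)$ has codimension $\ge d$ in $X\times\sigma$ for each face $\sigma$, including $\sigma=\Delta^n$. Good subsets are stable under finite unions, and under pull-back by the cosimplicial structure maps and by smooth maps in $X$.

For a presheaf $\sP$ and an open subscheme $V\subset X$, put
\[
\begin{aligned}
\sP^{(d)}(V_X,n)&:=\colim_W\sP^W(V\times\Delta^n),\\
\sP^{(0/d)}(V_X,n)&:=\colim_W\sP(V\times\Delta^n\setminus W).
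\end{aligned}
\]
Here $W$ runs over the good subsets of $X\times\Delta^n$, and $\sP$ is pointed in the first formula. We omit the subscript when $V=X$, and we omit $n$ to denote the realization. The same formulas apply to presheaves of spectra. For a pointed motivic space $\sF$ we have the fiber sequences
\begin{equation}\label{eq:fiber}
\sF^{(d)}(X,n)\to\sF(X\times\Delta^n)\simeq\sF(X)\to\sF^{(0/d)}(X,n).
\end{equation}

We also need a variant with equidimensional supports, in the spirit of \cite{FS}, and with auxiliary parameters. A closed subset $W\subset X\times\A^M\times\Delta^n$ is \emph{fiberwise good over $V\subset X$} if $W_v\subset\A^M_{k(v)}\times\Delta^n$ is good for each point $v\in V$. Put
\[
R\sP(X,n):=\colim_{M,W}\sP(X\times\A^M\times\Delta^n\setminus W),
\]
where $W$ is fiberwise good over $X$, and the colimit in $M$ is along the projections $\A^{M+1}\to\A^M$. The realization $R\sP$ is a presheaf on $\Sm/k$, for all morphisms, and it receives a map from $\sP$. A subset which is fiberwise good over $X$ is good. Hence there is a map
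\begin{equation}\label{eq:compare}
R\sP(X)\to\colim_M\sP^{(0/d)}(X\times\A^M),
\end{equation}
natural for smooth morphisms.

For an order-preserving map $\tau:[n]\to[1]$, let $u_\tau$ be the function $\sum_{\tau(i)=1}t_i$ on $\Delta^n$. For each structure map $g$ we have $u_{\tau g}=u_\tau\circ g$. All our simplicial homotopies will be written with these functions.

\subsection{First properties}
Let $\sU(X)$ be the full subcategory of $X$-schemes isomorphic to $\A^N_X\setminus Z$, for some $N$ and some closed $Z$ of codimension $\ge d$. Define $\sU'(X)$ similarly, requiring $Z$ to have codimension $\ge d$ in each fiber over $X$. The formula for $\sP^{(0/d)}(X)$ makes sense for a presheaf on $\sU(X)$, and the formula for $R\sP(X)$ makes sense for a presheaf on $\sU'(X)$. Both commute with colimits in $\sP$.

\begin{lem}\label{lem:contract}
\begin{enumerate}
\item If $k$ is infinite and $\sP$ is a representable presheaf on $\sU(X)$, then $\sP^{(0/d)}(X)$ is contractible.
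\item If $k$ is arbitrary and $\sP$ is a representable presheaf on $\sU'(X)$, then $R\sP(X)$ is contractible.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sP$ be represented by $\A^N_X\setminus Z$. In (1), the simplicial set $A=\sP^{(0/d)}(X,-)$ is the subset of
\[
n\mapsto\colim_W\sO(X\times\Delta^n\setminus W)^N
\]
consisting of the $\phi$ for which $W\cup\phi^{-1}(Z)$ is good. A general $c\in k^N$ is a vertex of $A$. Let $A'\subset A$ be a finite simplicial subset, and consider the simplicial homotopy on $A'\times\Delta[1]$ given by
\[
H(\phi,\tau)=(1-u_\tau)\phi+u_\tau c.
\]
We claim that $H$ takes values in $A$ for general $c$.

Fix $(\phi,\tau)$ and a face $\sigma$. On the part of $X\times\sigma\setminus W$ where $u_\tau=0$, the inverse image of $Z$ lies in $\phi^{-1}(Z)$. On the part where $u_\tau\neq0$, let $c$ vary in $\A^N$. The total map to $\A^N_X$ is then smooth, so the inverse image of $Z$ has codimension $\ge d$, and the same holds in the fiber over a general $c$. As $A'\times\Delta[1]$ has finitely many non-degenerate simplices, the claim follows. Thus each inclusion $A'\to A$ is null-homotopic.

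For (2), all of $A'$ is defined over a single $\A^M$. Take for $c$ the last $N$ coordinates of $\A^{M+N}$. The same argument applies in each fiber over $X$, and there is no need to specialize $c$.
\end{proof}

\begin{prop}\label{prop:homotopy}
Let $k$ be infinite. For every presheaf $\sP$, the map $\sP^{(0/d)}(X)\to\sP^{(0/d)}(X\times\A^1)$ is an equivalence.
\end{prop}

\begin{proof}
The map is defined for presheaves on $\sU(X)$, and both sides commute with colimits. If $\sP$ is represented by $U$, its restriction to $\sU(X\times\A^1)$ is represented by $U\times\A^1$. Both sides are then contractible by Lemma~\ref{lem:contract}.
\end{proof}

\section{Localization}

\subsection{The localization theorem for spaces}

\begin{thm}\label{thm:loc}
Let $k$ be a field, $\sF$ a $(d-1)$-connected pointed motivic space, and $V\subset X$ an open immersion in $\Sm/k$. Then:
\begin{enumerate}
\item $\sF^{(0/d)}(V_X,n)$ is connected for every $n$.
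\item $\sF^{(0/d)}(V_X)\to\sF^{(0/d)}(V)$ is an equivalence.
\item $\sF^{(0/d)}(X)\to\sF^{(0/d)}(X\times\A^1)$ is an equivalence.
\end{enumerate}
\end{thm}

We prove this here for infinite $k$, leaving finite fields to \S\ref{sec:finite}. We use the following result, which rests on \cite{Bl,L1}. It imposes no condition on the presheaf.

\begin{thm}[{Levine \cite[Theorem 3.2.1]{L3}}]\label{thm:levine}
Let $k$ be infinite and let $E$ be any presheaf of spectra on $\Sm/k$. Then $E^{(d)}(V_X)\to E^{(d)}(V)$ is an equivalence.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:loc} for $k$ infinite]
For (1), we may assume $X$ irreducible. Let $s$ be a section on $V\times\Delta^n\setminus W$, with $W\subset X\times\Delta^n$ good. By Lemma~\ref{lem:extend}(1), $s$ extends to $V\times\Delta^n\setminus Z$, where $Z\subset W$ is closed in $V\times\Delta^n$ and has codimension $\ge d+1$.

Embed $\Delta^n$ in $\P^n$ by its barycentric coordinates, and let $\bar Z$ be the closure of $Z$ in $X\times\P^n$. For $c\in\Delta^n(k)$, let $J_c\subset X\times\Delta^n$ be the set of $(x,t)$ such that $t,z,c$ are linearly dependent for some $(x,z)\in\bar Z$. This set is closed, as $\P^n$ is proper.

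We claim that $J_c$ is good for general $c$. Fix a face $\sigma$. The points of $J_c$ arising from $z=t$ lie in $W$. The quadruples $(x,z,t,c)$ with $(x,z)\in\bar Z$, $t\in\sigma$, $z\neq t$, and $c$ on the line through $z$ and $t$, form a set of dimension at most
\[
\dim Z+\dim\sigma+1\le\dim X+\dim\sigma+n-d.
\]
Its fiber over a general $c$ has dimension $\le\dim X+\dim\sigma-d$. This proves the claim.

On $V\times\Delta^n\setminus(W\cup J_c)$, the homotopy
\[
(x,t,u)\mapsto(x,(1-u)t+uc),\qquad u\in\A^1,
\]
avoids $Z$. So the restriction of $s$ is pulled back from a section on an open subset of $V$. By Lemma~\ref{lem:extend}(2), that section is null outside a closed subset of codimension $\ge d$. Let $Z'$ be the closure of this subset in $X$. Then $s$ is null outside the good subset $W\cup J_c\cup(Z'\times\Delta^n)$, which proves (1).

For (2), apply Theorem~\ref{thm:levine} to the presheaf $E(Y)=\Sigma^\infty(\Omega\sF(Y))$, without sheafifying. Taking the cofibers of the maps to $|E(V\times\Delta^\bullet)|$, we see that
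\[
(\Omega\sF)^{(0/d)}(V_X)\to(\Omega\sF)^{(0/d)}(V)
\]
is a homology isomorphism. By (1) and (R1), this map is obtained by looping the map in (2). A homology isomorphism of loop spaces is an equivalence, since their components are simple. Both spaces in (2) are connected, so (2) follows.

Assertion (3) is Proposition~\ref{prop:homotopy}.
\end{proof}

\subsection{Descent}

\begin{cor}\label{cor:descent}
Let $\sF$ be a $(d-1)$-connected pointed motivic space.
\begin{enumerate}
\item For $Z\subset X$ closed, the fiber of $\sF^{(0/d)}(X)\to\sF^{(0/d)}(X\setminus Z)$ is the realization of
\[
n\mapsto\colim_W\sF^{Z\times\Delta^n}(X\times\Delta^n\setminus W),
\]
where $W$ runs over the good subsets of $X\times\Delta^n$ contained in $Z\times\Delta^n$.
\item If $\codim_XZ\ge d$, then $\sF^{(0/d)}(X)\simeq\sF^{(0/d)}(X\setminus Z)$.
\item $\sF^{(0/d)}$ takes $\emptyset$ to a point and elementary Nisnevich squares to cartesian squares.
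\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:loc} and (R1), the fiber is given by the formula in (1), with $W$ running over all good subsets. Excision lets us replace $W$ by $W\cap(Z\times\Delta^n)$, which proves (1).

The space $\sF^{(0/d)}(X\setminus Z)$ is connected, so (2) and the assertion on squares in (3) may be checked on the fibers over the base-point. In (2), $Z\times\Delta^n$ is itself good, so the fiber is contractible. In (3), excision shows that the fiber is unchanged on replacing $X$ by an \'etale neighborhood of $Z$.
\end{proof}

\section{Functoriality and a local moving lemma}

In this section $k$ is arbitrary. Theorem~\ref{thm:loc} is not used before \S\ref{sub:B}.

\subsection{The functor $R$}
Let $\sW$ be the class of morphisms $U\to Y$ with $Y\in\Sm/k$ and $U\in\sU'(Y)$, and let $L_{\sW}$ be the localization of presheaves at $\sW$. The next result is an instance of the calculus of fractions; compare \cite[\S7.2]{Ci}.

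\begin{prop}\label{prop:R}
For each presheaf $\sP$ on $\Sm/k$ there is an equivalence $R\sP\simeq L_{\sW}\sP$ under $\sP$.
\end{prop}

\begin{proof}
Take $U\to Y$ in $\sW$, and fix $X$. The restriction to $\sU'(X)$ of the presheaf represented by $Y$ is a colimit of representable presheaves $U_\alpha$. Since colimits are universal, the restriction of $U$ is the colimit of the $U_\alpha\times_YU$, and these schemes again belong to $\sU'(X)$. By Lemma~\ref{lem:contract}(2), $RU(X)\to RY(X)$ is an equivalence.

As $R$ preserves colimits, it follows that $R\sP\to RL_{\sW}\sP$ is an equivalence. On the other hand, $L_{\sW}\sP\to RL_{\sW}\sP$ is an equivalence in each simplicial degree, because the projections $X\times\A^M\times\Delta^n\setminus W\to X$ belong to $\sW$.
\end{proof}

\subsection{Finite projections}
As in Gabber's presentation lemma \cite{CHK}, we shall transport supports to an affine space by excision.

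Let $\pi:X\to X'$ be a finite morphism in $\Sm/k$, with \'etale locus $X^\et$. The diagonal of $X^\et$ is open in $X\times_{X'}X$; let $\Sigma$ be its complement. For $Z\subset X$ closed, define the closed subset
\[
Z^+:=p_1(\Sigma\cap p_2^{-1}Z)\subset X.
\]
Thus a geometric point lies in $Z^+$ if it has the same image as a different geometric point of $Z$, or if it lies in $Z\setminus X^\et$.

\begin{lem}\label{lem:transport}
Let $W\subset Z\subset X$ be closed subsets, and put
\[
Z'=\pi(Z),\quad W'=\pi\bigl(W\cup(Z\cap Z^+)\bigr),\quad O=X^\et\setminus(Z^+\cup\pi^{-1}W').
\]
Then $O\subset X\setminus W$, and $O\to X'\setminus W'$ is an \'etale neighborhood of $Z'\setminus W'$, with inverse image $Z\cap O$.
\end{lem}

\begin{proof}
A geometric point of $Z'\setminus W'$ has a preimage $z\in Z\setminus Z^+$. Then $z\in X^\et$, and all other preimages lie in $Z^+$. So $z$ is the unique preimage in $O$. An \'etale morphism which is bijective on geometric points is an isomorphism.
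\end{proof}

\begin{lem}\label{lem:project}
Let $X\in\Sm/k$ be affine and irreducible of dimension $m\ge1$. Let $B$ be a proper closed subset and $x\in B$ a closed point. There is a finite morphism $\pi:X\to\A^m$ with
\[
x\in X^\et\setminus B^+,\qquad\pi(x)\notin\pi(B\cap B^+).
\]
\end{lem}

\begin{proof}
It suffices to find a finite $\pi$, \'etale at $x$, with $k(\pi(x))=k(x)$, such that $x$ is the only point of $B$ over $\pi(x)$.

The scheme $\xi=\Spec\sO_{X,x}/\mathfrak m_x^2$ admits a closed immersion $(h_1,\ldots,h_m)$ into $\A^m$. If $k$ is infinite, take a general linear projection of $X$; it separates the geometric points and tangent vectors of $\xi$. If $k$ is finite, the $k$-scheme $\xi$ depends only on $m$ and $k(x)$, and $\A^m$ has a point with residue field $k(x)$. Any $\pi$ extending this immersion is unramified, hence \'etale, at $x$, and has $k(\pi(x))=k(x)$.

By Noether normalization there is a finite map $(g_1,\ldots,g_m):X\to\A^m$ with $g_m=0$ on $B$. Let $h$ be any function on $X$ and $P$ a monic polynomial of large degree. Replacing one coordinate $g_i$ by $g_i'=h+P(g_i)$ preserves finiteness. Indeed, substituting $h=g_i'-P(g_i)$ in an integral equation for $h$ over $k[g_1,\ldots,g_m]$ gives an integral equation for $g_i$ over the ring generated by the new coordinates. We may choose $P$ so that $P(g_i)$ vanishes on a given finite subscheme. So we can prescribe the restriction of $g_i'$ to any finite closed subscheme.

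Do this for $i=1,\ldots,m-1$ in turn, with $g_i'|_\xi=h_i$. Since $g_m=0$ on $B$, the resulting map $B\to\A^{m-1}$ is finite. Let $x,x_1,\ldots,x_r$ be the points of $B$ with the same image as $x$. Choose $\epsilon\in\{0,1\}$ different from $h_m(x)$. Finally, replace $g_m$ by a function $g_m'$ with $g'_m|_\xi=h_m$ and $g_m'(x_j)=\epsilon$ for all $j$.
\end{proof}

\subsection{The moving lemma}
Let $\sF$ be a pointed Nisnevich sheaf and $x\in X$ a closed point. Write $P_n=\A^M\times\Delta^n$, and put
\[
\Phi_n(X,x):=\colim\sF^Z(V\times P_n\setminus W).
\]
The colimit is over the Zariski neighborhoods $V$ of $x$, all $M$, and the closed subsets $W\subset Z\subset V\times P_n$ with $Z$ good and $W$ fiberwise good over $V$. Thus $\Phi_n(X,x)$ is the fiber, in degree $n$, of the map which \eqref{eq:compare} induces on Zariski stalks at $x$. Let $\Phi^0_n(X,x)$ be the variant in which $M$ is kept equal to $0$.

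\begin{thm}\label{thm:moving}
The space $|\Phi(X,x)|$ is contractible. If $d=1$, then $|\Phi^0(\A^1,0)|$ is contractible as well.
\end{thm}

\begin{proof}
A \emph{system} on $V$ consists of an integer $M$ and closed subsets $W_n\subset Z_n\subset V\times P_n$, $n\ge0$, with $Z_n$ good, such that
\[
g^{-1}W_n\subset W_{n'},\qquad g^{-1}Z_n\subset Z_{n'}
\]
for all structure maps $g:\Delta^{n'}\to\Delta^n$. It defines the simplicial space
\[
\sF(Z,W):\ n\mapsto\sF^{Z_n}(V\times P_n\setminus W_n).
\]
This maps to $\Phi(X,x)$ if all the $W_n$ are fiberwise good over one neighborhood of $x$. Moreover, $\Phi(X,x)$ is the filtered colimit of the $\sF(Z,W)$ over those systems which are generated, under pull-back and union, by finitely many pairs with $W$ fiberwise good over $V$. It suffices to show, for each of these, that $|\sF(Z,W)|\to|\Phi(X,x)|$ is null-homotopic.

\emph{Step 1: affine space.} Consider any system on $\A^m$ with the $W_n$ fiberwise good over a neighborhood $V'$ of a closed point $y$. Using $m$ new parameters $\lambda$, define
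\begin{gather*}
h_\tau:V'\times\A^M\times\A^m\times\Delta^n\to\A^m\times\A^M\times\Delta^n,\\
h_\tau(v,a,\lambda,t)=(v+u_\tau(t)\lambda,a,t).
\end{gather*}
Where $u_\tau=0$, this is the projection. Where $u_\tau\neq0$, its restriction to the fiber over $v\in V'$ and to a face $\sigma$ is an open immersion into $(\A^m\times\A^M\times\sigma)_{k(v)}$. On this second locus the inverse image of $Z_n$ therefore has codimension $\ge d$ in each fiber and each face.

It follows that $h_\tau^{-1}Z_n$ is good and that $h_\tau^{-1}W_n$ is fiberwise good over $V'$. The pull-backs $h_\tau^*$ thus define a simplicial homotopy
\[
\sF(Z,W)\times\Delta[1]\to\Phi(\A^m,y).
\]
At $\tau=0$ it is the canonical map. At $\tau=1$ the set $h_1^{-1}Z_n$ is itself fiberwise good, so the map factors through $\sF(h_1^{-1}Z,h_1^{-1}Z)\simeq*$. Hence the canonical map is null-homotopic.

\emph{Step 2: the general case.} Take a finitely generated system as above. We may assume that $V=X$ is affine and irreducible, of dimension $m$. If $m=0$, each $Z_n$ is fiberwise good, and the map factors through $\sF(Z,Z)\simeq*$. Suppose $m\ge1$. A good subset is fiberwise good over a dense open subset of $X$. By finite generation, there is then a proper closed subset $B\ni x$ such that all the $Z_n$ are fiberwise good over $X\setminus B$.

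Choose $\pi:X\to\A^m$ as in Lemma~\ref{lem:project}, and put $y=\pi(x)$. Apply Lemma~\ref{lem:transport} to $\pi\times\id_{P_n}$ and $W_n\subset Z_n$, obtaining $Z_n'$, $W_n'$ and $O_n$. The operations defining $Z_n^+$, $Z_n'$ and $W_n'$ preserve inclusions and commute with pull-back by structure maps. Also, $Z_n'$ is good because $\pi$ is finite. So $(Z',W')$ is a system on $\A^m$, and the $O_n$ form a cosimplicial scheme.

The fiber of $Z_n^+$ over a geometric point $v$ of $X$ is the union of the fibers $(Z_n)_{v'}$ with $(v,v')\in\Sigma$. Hence $Z_n^+$ is fiberwise good over $X\setminus B^+$, and $Z_n\cap Z_n^+$ is fiberwise good over $X\setminus(B\cap B^+)$. Consequently $W_n'$ is fiberwise good over the neighborhood
\[
V'=\A^m\setminus\pi(B\cap B^+)
\]
of $y$, and the complement of $O_n$ is fiberwise good over the neighborhood $(X^\et\cap\pi^{-1}V')\setminus B^+$ of $x$.

The map $\sF(Z,W)\to\Phi(X,x)$ therefore factors through the bottom row of the commutative diagram
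\[
\begin{array}{ccc}
\sF(Z',W')&\longrightarrow&\Phi(\A^m,y)\\[2pt]
{\scriptstyle\pi^*}\big\downarrow&&\big\downarrow{\scriptstyle\pi^*}\\[2pt]
\sF^{Z_\bullet}(O_\bullet)&\longrightarrow&\Phi(X,x).
\end{array}
\]
The left-hand map is an equivalence by excision, and the top map is null-homotopic on realizations by Step 1. This proves the first assertion.

\emph{Step 3: the variant.} Let $d=m=1$, $M=0$ and $x=0$. Both goodness conditions can now be tested at the vertices of $\Delta^n$. In Step 2, shrink $X$ so that $B=\{x\}$. Then $Z_n'$ is fiberwise good over $\A^1\setminus y$. In Step 1, remove the point $y-1$ from $V'$ and put $\lambda=1$. At a vertex, $u_\tau$ is $0$ or $1$. In the first case $h_\tau$ is the inclusion there. In the second case $h_\tau^{-1}Z_n'$ is empty over that vertex. So the homotopy takes values in $\Phi^0$, and the argument concludes as before.
\end{proof}

\subsection{The proof of Theorem B}\label{sub:B}
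Call a motivic space $\sG$ \emph{$d$-local} if $\sG(Y)\to\sG(Y\setminus W)$ is an equivalence whenever $\codim_YW\ge d$. By definition, $L_d$ is the reflection onto the $d$-local spaces. Each $d$-local space is $\sW$-local.

\begin{proof}[Proof of Theorem B]
By Theorem~\ref{thm:loc}(3), the target of \eqref{eq:compare} for $\sF$ is equivalent to $\sF^{(0/d)}(X)$. By Corollary~\ref{cor:descent}, this target is a Zariski sheaf. By Theorem~\ref{thm:loc}(1), (R1) and Theorem~\ref{thm:moving}, the map \eqref{eq:compare} is an equivalence on Zariski stalks at closed points. These stalks detect equivalences of Zariski sheaves, because $X$ is Jacobson, noetherian and of finite dimension.

Let $\sG$ be the Zariski sheafification of $R\sF$ on $\Sm/k$. We have shown that $\sG(X)\simeq\sF^{(0/d)}(X)$, naturally for smooth morphisms. The conditions defining a $d$-local motivic space involve only smooth morphisms. So $\sG$ satisfies them, by Theorem~\ref{thm:loc}(3) and Corollary~\ref{cor:descent}. By Proposition~\ref{prop:R}, the maps $\sF\to R\sF\to\sG$ induce equivalences on spaces of maps to any $d$-local motivic space. Thus $\sG\simeq L_d\sF$.
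\end{proof}

\begin{cor}\label{cor:exact}
\begin{enumerate}
\item For a $(d-1)$-connected pointed motivic space $\sF$, there is a fiber sequence
\[
\sF^{(d)}(X)\to\sF(X)\to(L_d\sF)(X).
\]
\item $L_d$ preserves fiber sequences whose three terms are $(d-1)$-connected.
\end{enumerate}
\end{cor}

\begin{proof}
The functor $(-)^{(0/d)}(X,n)$ preserves fiber sequences, and we have \eqref{eq:fiber}. Apply Theorem~\ref{thm:loc}(1), (R1) and Theorem B.
\end{proof}

\begin{rem}
For $d=1$, connectedness cannot be omitted from Theorem B. Let $C$ be an elliptic curve over an algebraically closed field $k$, and let $\sF=C\setminus0$. Then $L_1\sF=C$, whereas $\sF^{(0/1)}(\Spec k)=C(k)\setminus0$. For $d\ge2$ we make no claim that the hypothesis of Theorem B is optimal.
\end{rem}

\section{Finite fields}\label{sec:finite}

We now prove Theorem~\ref{thm:loc} for a finite field $k$.

\subsection{Codimension one}
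Let $d=1$. We may assume that $X$ is irreducible, with function field $K$, and that $V$ is non-empty. For a local ring $A$, let $\Delta^n_{0,A}$ be the semi-local scheme of $\Delta^n_A$ at the vertices of its closed fiber. A closed subset of $X\times\Delta^n$ is good exactly when it contains $X\times v$ for no vertex $v$. Hence
\[
\sF^{(0/1)}(V_X,n)\simeq\sF^{(0/1)}(V,n)\simeq\sF(\Delta^n_{0,K}),
\]
which proves (2). A section over $\Delta^n_{0,K}$ extends to a quasi-projective open subset meeting each $X\times v$, and it is null at the generic point. Choosing a closed point in each of these intersections, we obtain (1) from Lemma~\ref{lem:generic}(1).

For (3), base change to $K$ reduces us to $X=\Spec K$ over the field $K$. The case of infinite $K$ is already known, so we may assume $X=\Spec k$. Let $A$ be the local ring of $\A^1$ at $0$. The map in (3) is the composition
\[
|\sF(\Delta^\bullet_{0,k})|\to|\sF(\Delta^\bullet_{0,A})|\to|\sF(\Delta^\bullet_{0,k(\A^1)})|.
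\]
The first map is an equivalence: restriction to $0$ is a homotopy inverse, by the homotopy $(v,t)\mapsto(u_\tau(t)v,t)$. By (1) and (R1), the second map has connected target and fiber $|\Phi^0(\A^1,0)|$. It is an equivalence by Theorem~\ref{thm:moving}.

\subsection{Higher codimension}
For $d\ge2$ we use field extensions of coprime degrees, as in \cite{L3}. The point is that the descent property assumed there is automatic for sections with support.

We need two results of Morel for perfect fields; see \cite{HK} for the presentation lemma on which they rely when $k$ is finite. First, the homotopy sheaves of a simply connected pointed motivic space are strictly $\A^1$-invariant, and its Postnikov truncations and connected covers are motivic spaces \cite[\S6.1]{Mo2}. Second, the endomorphism ring of the $S^1$-suspension spectrum of $\P^1$ is $GW(k)$, and the map $t\mapsto t^r$ has rank $r$ \cite[Corollary 6.43 and Lemma 3.14]{Mo2}.

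\begin{lem}\label{lem:galois}
Let $k'/k$ be an extension of finite fields, with degree $r$ and Galois group $G$. Let $E$ be an $S^1$-spectrum, and let $W\subset Y$ be closed of codimension $\ge1$. Then
\[
E^W(Y)[1/r]\to\bigl(E^{W_{k'}}(Y_{k'})[1/r]\bigr)^{hG}
\]
is an equivalence.
\end{lem}

\begin{proof}
Write $z=\Spec k'$ as the zero locus in $\A^1$ of a monic polynomial $f$ of degree $r$. In $S^1$-spectra, let $C$ be the cofiber of $(z_+)_{hG}\to S^0$. Since $z\times z\cong G\times z$, we have $z_+\wedge C=0$. The composition
\[
\P^1\xrightarrow{f}\P^1\xrightarrow{\sim}\P^1/(\P^1\setminus0)
\]
factors through $\P^1/(\P^1\setminus z)\simeq T\wedge z_+$. Thus $f$ acts as zero on $T\wedge C$.

Linear interpolation makes $f$ homotopic to $t^r$, so its class in $GW(k)$ has rank $r$. The augmentation ideal of $GW(k)$ has square zero, because $k$ is finite. Hence $r^2=f\cdot(2r-f)$ kills $T\wedge C$. By (P), a power of $r$ kills $(Y/(Y\setminus W))\wedge C$. The fiber of the map in the statement is the spectrum of maps from this object to $E[1/r]$, so it vanishes.
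\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc} for $k$ finite and $d\ge2$]
For $\ell=2,3$, let $k_\ell$ be the union of the extensions of $k$ of $\ell$-power degree. The theorem holds over $k_\ell$. A good subset defined over an algebraic extension lies in the base change of a good subset defined over $k$, namely its image. So we may always use supports defined over $k$.

First let $\sF=K(M,j)$, with $M$ strictly $\A^1$-invariant and $j\ge d$. Take $\alpha\in H^j(V\times\Delta^n\setminus W,M)$. After enlarging $W$, we may assume that $\alpha$ dies over a finite subextension of $k_2$ and over a finite subextension of $k_3$. By Lemma~\ref{lem:galois}, its boundary in $H^{j+1}_W(V\times\Delta^n,M)$ is killed by a power of $2$ and by a power of $3$, so it is zero. Thus $\alpha$ comes from $H^j(V\times\Delta^n,M)=H^j(V,M)$. By Lemma~\ref{lem:extend}(2), it vanishes outside a good subset. This proves (1) for $K(M,j)$.

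Put $E=\Sigma^jHM$. By (1), applied for all $j'\ge j$, the spectra $E^{(0/d)}(V_X,n)$ are connective. Hence $\sF^{(0/d)}(V_X)\simeq\Omega^\infty E^{(0/d)}(V_X)$. Since $E$ is homotopy invariant, (2) and (3) are therefore equivalent to the vanishing of the cofibers of
\[
E^{(d)}(V_X)\to E^{(d)}(V),\qquad E^{(d)}(X)\to E^{(d)}(X\times\A^1).
\]
Let $D$ be either cofiber. On spectra in which $r$ is invertible, $(-)^{hG}$ commutes with colimits and takes invariants on homotopy groups. So Lemma~\ref{lem:galois} shows that the kernel of $\pi_*D\to\pi_*D_{k'}$ is $r$-power torsion. As $D$ vanishes after base change to $k_2$ and to $k_3$, we get $D=0$.

Now let $\sF$ be any $(d-1)$-connected space, and consider the fiber sequences
\[
K(\pi_j\sF,j)\to\tau_{\le j}\sF\to\tau_{\le j-1}\sF,\qquad\tau_{>j}\sF\to\sF\to\tau_{\le j}\sF.
\]
The first gives (1) for each $\tau_{\le j}\sF$, by induction. With (R1), it then gives (2) and (3) for $\tau_{\le j}\sF$. For $j\ge\dim V+n$, the space of sections of $\tau_{>j}\sF$ on any open subset of $V\times\Delta^n$ is connected, by Lemma~\ref{lem:extend}(3). So the second sequence gives (1) for $\sF$.

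Finally, apply (1) to $\Omega^i\tau_{>j}\sF$ for $0\le i\le j-d+1$. We find that $(\tau_{>j}\sF)^{(0/d)}(V_X,n)$ is $(j-d+1)$-connected, for all $V$, $X$ and $n$. The connectivity of $\sF^{(0/d)}(V_X)\to(\tau_{\le j}\sF)^{(0/d)}(V_X)$ therefore tends to infinity with $j$, and (2) and (3) follow for $\sF$.
\end{proof}

Theorem~\ref{thm:loc}, Theorem B and their corollaries are now proved over every field.

\section{The slice tower}

\subsection{The proof of Theorem A(1)}
We need one more lemma. Its proof uses the weak connectivity method of Morel \cite{Mo1} and Ayoub \cite{Ay}; see also \cite{Ba}.

\begin{lem}\label{lem:conn}
Every object of $\sC_d(k)$ is $(d-1)$-connected.
\end{lem}

\begin{proof}
Base change to a function field $K$ takes $\sC_d(k)$ into $\sC_d(K)$. By Lemma~\ref{lem:generic}(2), it is thus enough to show that $\sF(\Spec k)$ is $(d-1)$-connected when $k$ is infinite and $\sF\in\sC_d(k)$.

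Call a presheaf $\sP$ \emph{weakly $c$-connected} if $\sP(S)$ is $(c-\dim S)$-connected for each henselization $S$ of a smooth scheme at a point. This property is preserved by sheafification, by filtered colimits, and by all colimits of pointed presheaves. If $\sP$ is a weakly $c$-connected sheaf, then $\sP(S\times\Delta^n)$ is $(c-\dim S-n)$-connected by Lemma~\ref{lem:extend}(3), so $\Sing\sP$ is weakly $c$-connected by (R2). Hence the property is preserved by motivic localization and by colimits in $\sH_*(k)$. It remains to show that the generators $Y/(Y\setminus W)$ are weakly $(d-1)$-connected motivic spaces.

Let $U\subset\A^m$ be open, with complement of codimension $\ge e\ge1$. By Lemma~\ref{lem:contract}(1), the simplicial set $U^{(0/e)}(X,-)$ is contractible for each $X$. Take the colimit over the \'etale neighborhoods $X$ defining $S$. For $n+\dim S<e$, a subset of codimension $\ge e$ misses $S\times\Delta^n$, so in these degrees the colimit is $U(S\times\Delta^n)$. Therefore $\Sing U$ is weakly $(e-2)$-connected.

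Now let $Z\subset\A^m$ be locally closed of codimension $\ge d$. Then $\partial Z=\bar Z\setminus Z$ has codimension $\ge d+1$. The cofiber of a map from a $(c-1)$-connected space to a $c$-connected space is $c$-connected. Thus the motivic space
\begin{equation}\label{eq:cell}
(\A^m\setminus\partial Z)/(\A^m\setminus\bar Z)
\end{equation}
is weakly $(d-1)$-connected.

For general $(Y,W)$, apply Lemma~\ref{lem:project} with $B=W$ on an irreducible affine neighborhood of a closed point $x\in W$. Then apply Lemma~\ref{lem:transport} to the pair $\emptyset\subset W$. This gives an open neighborhood $O$ of $x$ such that, for each open $O'\subset O$, excision identifies $O'/(O'\setminus W)$ with the space \eqref{eq:cell} for $Z=\pi(W\cap O')$. These neighborhoods cover $W$. By Zariski descent, $Y/(Y\setminus W)$ is a colimit of spaces of the form \eqref{eq:cell}.
\end{proof}

\begin{proof}[Conclusion of the proof]
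By the universal property of $c_d\sF\to\sF$, the map $(c_d\sF)^W(Y)\to\sF^W(Y)$ is an equivalence whenever $\codim_YW\ge d$. So the left-hand map of Theorem A(1) is an equivalence in each simplicial degree.

Let $\sG$ be a $d$-local pointed motivic space. The space of pointed maps to $\sG$ from a generator of $\sC_d(k)$ is contractible, hence so is the space of pointed maps from any object of $\sC_d(k)$. Thus $L_dc_d\sF\simeq*$. By Lemma~\ref{lem:conn} we may apply Corollary~\ref{cor:exact}(1) to $c_d\sF$, which shows that the right-hand map is an equivalence.
\end{proof}

These equivalences are compatible with the maps of the two towers. In particular, $X\mapsto\sF^{(d)}(X)$ extends from smooth morphisms to a motivic space.

\begin{cor}\label{cor:class}
A pointed motivic space $\sF$ lies in $\sC_d(k)$ if and only if it is $(d-1)$-connected and $L_d\sF\simeq*$.
\end{cor}

\begin{proof}
We have just seen that the conditions are necessary. If they hold, then $(c_d\sF)(X)\simeq\sF^{(d)}(X)\simeq\sF(X)$, by Theorem A(1) and Corollary~\ref{cor:exact}(1).
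\end{proof}

\subsection{Perfect fields}

\begin{prop}\label{prop:whitehead}
Let $k$ be perfect. A map $g:\sF\to\sG$ in $\sC_d(k)$ is an equivalence if $\Omega^d_Tg$ is an equivalence.
\end{prop}

\begin{proof}
Let $\sN$ be the fiber of $g$, and let $K$ be a function field. By Theorem A(1), $g(K)$ is the realization of the maps
\[
\colim_W\sF^W(\Delta^n_K)\to\colim_W\sG^W(\Delta^n_K),
\]
with $W$ good. For $n<d$ each $W$ is empty. For $n=d$ it is a finite set of closed points $w$. As $k$ is perfect, each $w$ spreads out to a smooth subscheme with trivial normal bundle. So purity identifies $\sF^W(\Delta^d_K)$ with $\prod_w(\Omega_T^d\sF)(k(w))$, naturally in $\sF$.

The maps above are therefore equivalences for $n\le d$. By (R2), $\sN(K)$ is $(d-1)$-connected, and then so is $\sN$, by Lemma~\ref{lem:generic}(2). Corollary~\ref{cor:exact} now gives $L_d\sN\simeq*$ and $\sN(X)\simeq\sN^{(d)}(X)$.

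On the other hand, $\Omega^d_T\sN\simeq*$. By (P), $\sN^W(Y)$ is then contractible whenever $\codim_YW\ge d$, so $\sN^{(d)}(X)\simeq*$. Thus $\sN\simeq*$. Since $\sG$ is connected, $g$ is an equivalence.
\end{proof}

The maps $f_d\sF\to\sF$ and $c_d\sF\to\sF$ both become equivalences after applying $\Omega_T^d$. Applying the proposition to $f_d\sF\to c_d\sF$ proves the ``if'' part of Theorem A(2).

\begin{rem}\label{rem:ABH}
The weakly $T^d$-cellular spaces of \cite[\S3]{ABH} form a class which contains $\Sigma^d_T\sH_*(k)$ and is also closed under cofiber extensions. For $k$ perfect they are $(d-1)$-connected ({\it loc.\ cit.}), and they are killed by $L_d$, since $d$-local spaces are $T^d$-null. By Corollary~\ref{cor:class} and Theorem A(2), they are exactly the objects of $\Sigma^d_T\sH_*(k)$. So extensions are not needed to generate this class, and the homotopy coniveau tower computes the weakly cellular covers as well.
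\end{rem}

\subsection{Imperfect fields}\label{sub:imperfect}
Suppose that $k$ has characteristic $p$ and that $a\in k$ is not a $p$th power. Put $k'=k(a^{1/p})$. With $\sK_d$ the Zariski sheaf of Quillen $K$-groups, define
\[
E(Y):=\cofib\bigl(R\Gamma(Y,\sK_d)\to R\Gamma(Y_{k'},\sK_d)\bigr)[d].
\]
On a smooth scheme over a field, the Gersten complex computes $\sK_d$-cohomology with supports, compatibly with flat pull-back \cite[\S7.5]{Q}. This gives \'etale excision. The cohomology is also homotopy invariant \cite{Ro}. So $E$ is an $S^1$-spectrum.

If $\codim_YW\ge d$, the Gersten complex with supports in $W$ has a single term, in degree $d$. This is the group $z^d_W(Y)$ of codimension $d$ cycles supported in $W$. Hence $E^W(Y)$ is the cofiber of the flat pull-back
\[
z^d_W(Y)\to z^d_{W_{k'}}(Y_{k'}).
\]
For $W=X\times0$ in $Y=X\times\A^d$, this map is an isomorphism, because $X_{k'}$ is reduced and homeomorphic to $X$. Thus $\Omega_T^dE=0$. For the closed point
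\[
W=\{t_1^p=a,\ t_2=\ldots=t_d=0\}\subset\A^d,
\]
the map is multiplication by $p$ on $\Z$, so $E^W(\A^d)=\Z/p$.

The motivic space $\sF=\Omega^\infty E$ therefore has $f_d\sF\simeq*$, while
\[
(c_d\sF)^W(\A^d)\simeq\sF^W(\A^d)\simeq\Z/p.
\]
This completes the proof of Theorem A for spaces.

\subsection{$S^1$-spectra}
For $S^1$-spectra, $f_d$ and $c_d$ are defined by the localizing subcategories generated by the suspension spectra of the same spaces as before. For $k$ perfect the two subcategories agree, by (P). For $k$ imperfect, the spectrum $E$ of \S\ref{sub:imperfect} has $f_dE=0$ and $c_dE\neq0$. This is the stable form of Theorem A(2).

For (1), write an $S^1$-spectrum $E$ as a sequence of pointed motivic spaces with $E_r\simeq\Omega E_{r+1}$. The spaces $c_dE_r$ form a prespectrum, since $\sC_d(k)$ is closed under suspension. Let
\[
E'=\colim_r\Sigma^{-r}\Sigma^\infty c_dE_r
\]
be the associated $S^1$-spectrum. It lies in the localizing subcategory defining $c_d$. Its spaces are $\colim_j\Omega^jc_dE_{r+j}$, and these are computed sectionwise. So $(E')^W(Y)\simeq E^W(Y)$ whenever $\codim_YW\ge d$, which means that $E'\simeq c_dE$. In particular, $(c_dE)^{(d)}(X)\to E^{(d)}(X)$ is an equivalence.

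Colimits of spectra can be computed levelwise on prespectra. Thus the map $(E')^{(d)}(X)\to E'(X)$ is induced by the maps of spaces $(c_dE_r)^{(d)}(X)\to(c_dE_r)(X)$. These are equivalences by the unstable theorem, and the proof of Theorem A is complete.

\subsection{A connectedness result}
We end with the unstable form of Voevodsky's connectedness conjecture. For $S^1$-spectra over an infinite perfect field this is \cite[Theorem 7.4.2]{L3}; for related results on spaces over a perfect field, see \cite{ABH}.

\begin{cor}
Let $k$ be a field and $d\ge1$. There is a natural equivalence $\Omega_Tc_{d+1}\simeq c_d\Omega_T$ of functors on $\sH_*(k)$. In particular, $\Omega_T\Sigma_T$ takes $\sC_d(k)$ to itself.
\end{cor}

\begin{proof}
Let $\sG$ be in $\sC_{d+1}(k)$, so that $\sG$ is $d$-connected. For a function field $K$, the space $\Omega_T\sG(K)$ is the fiber of $\sG(\P^1_K)\to\sG(K)$. It is $(d-1)$-connected by Lemma~\ref{lem:extend}(3), and hence so is $\Omega_T\sG$, by Lemma~\ref{lem:generic}(2). Corollary~\ref{cor:descent}(1) and excision identify $(\Omega_T\sG)^{(0/d)}(X)$ with the fiber of
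\[
\sG^{(0/d+1)}(X\times\A^1)\to\sG^{(0/d+1)}(X\times(\A^1\setminus0)).
\]
Both terms are contractible by Theorem B and Corollary~\ref{cor:class}. The same two results then show that $\Omega_T\sG$ lies in $\sC_d(k)$.

Take $\sG=c_{d+1}\sF$. Since $\Sigma_T$ takes $\sC_d(k)$ into $\sC_{d+1}(k)$, the map $\Omega_T\sG\to\Omega_T\sF$ has the universal property of $c_d\Omega_T\sF\to\Omega_T\sF$.
\end{proof}

\end{document}
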